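\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\hs}[1]{\lVert#1\rVert_{\mathrm{HS}}}
\newcommand{\jap}[1]{\langle#1\rangle}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\bb}{{\mathsf b}}
\newcommand{\dd}{{\mathrm{d}}}
\newcommand{\e}{{\varepsilon}}
\newcommand{\Sine}{\mathrm{Sine}}

\numberwithin{equation}{section}
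\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Wigner--Dyson statistics for the scattering matrix]{Wigner--Dyson statistics for the scattering matrix of random Schr\"odinger operators in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the eigenvalues of the scattering matrix for two-dimensional Schr\"odinger operators whose short-range potentials have a Gaussian random part.
We prove that the gaps between these eigenvalues follow the laws of random matrix theory.
The orthogonal class appears for electric potentials, and the unitary class when a random magnetic potential is added.
The result holds at high energy, from weak to strong disorder, and also almost surely for a single operator at a fixed energy.
\end{abstract}

\maketitle

\section{Main result and discussion}\label{sec.a}

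\subsection{Main result}
Let $S(k)$ be the scattering matrix at the energy $k^2$ for the pair of operators $-\Delta$ and
$$
H=(i\nabla+A)^2+V\quad\text{in}\quad L^2(\R^2),
$$
where $V$ and $A$ are smooth, real and short-range. It is a unitary operator which differs from the identity by a compact one.
Bulger and Pushnitski \cite{BP} found the asymptotic density of its eigenvalues as $k\to\infty$.
Here we describe the eigenvalues on the scale of the distance between neighbours.
Since the work of Bl\"umel and Smilansky \cite{BS} it has been expected that, for a chaotic or disordered scatterer, they are spaced as in Dyson's circular ensembles. The ensemble should be orthogonal ($\beta=1$) without a magnetic field and unitary ($\beta=2$) with one. We prove this for disordered scatterers.

Let $\xi_0,\xi_1,\xi_2$ be independent copies of a real centred stationary Gaussian field on $\R^2$. We assume that its covariance is a Schwartz function with positive Fourier transform, for instance $e^{-|x|^2}$. Put $\vec\xi=(\xi_1,\xi_2)$ and fix $\rho>1$.

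Let $\Sine_\beta$ be the point process of unit intensity which is the bulk limit of the circular, or equivalently the Gaussian, ensemble with parameter $\beta\in\{1,2\}$.
A \emph{gap statistic} is a bounded function $F$ on $[0,\infty)^p$ which is homogeneous of degree zero and continuous on $(0,\infty)^p$.
We write $\jap{F}_\beta$ for the mean of $F$ on $p$ consecutive gaps of $\Sine_\beta$ (with respect to the Palm measure).
Take the $n$ eigenvalues of $S(k)$ farthest from $1$, and write them as $e^{i\theta_j}$ with $0\le\theta_1\le\dots\le\theta_n<2\pi$. Set
\begin{equation}\label{eq.D}
\cD_n(F)=\max_{m\le n-p}\ \frac1n\Bigl|\sum_{j=1}^m\bigl(F(\theta_{j+1}-\theta_j,\dots,\theta_{j+p}-\theta_{j+p-1})-\jap{F}_\beta\bigr)\Bigr|.
\end{equation}
Because of the maximum, this quantity controls the statistics in all arcs at once.

\begin{theorem}\label{thm.high}
There is $\e_0=\e_0(\rho)>0$ with the following property. Fix $L,c>0$ and let
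$$
V(x)=k^2\bigl(V_0(x)+\lambda\jap{x}^{-\rho}\xi_0(kx)\bigr),\qquad
A(x)=\begin{cases}0,&\beta=1,\\ k\bigl(A_0(x)+\lambda\jap{x}^{-\rho}\vec\xi(kx)\bigr),&\beta=2.\end{cases}
$$
Here $k^{-1/2-\e_0}\le\lambda\le k^L$, and $V_0$, $A_0$ are arbitrary smooth non-random potentials, possibly depending on $k$, with supports in the unit disc and $C^1$-norms at most $k^L$. Let
\begin{equation}\label{eq.n}
n=\bigl\lceil c\,k\max\{1,\lambda^2k\}^{1/(2\rho-1)}\bigr\rceil .
\end{equation}
Then for every gap statistic $F$ and every $\eta>0$,
$$
\mathbb P\bigl(\cD_n(F)>\eta\bigr)=O(k^{-\infty}),\qquad k\to\infty.
$$
\end{theorem}

The same law governs the infinite sequence of eigenvalues of one scattering matrix.

\begin{theorem}\label{thm.fixed}
Fix $k>0$, $g>0$ and $V_0,A_0\in C_0^\infty(\R^2)$. Let $V=V_0+g\jap{x}^{-\rho}\xi_0$. Let $A=0$ if $\beta=1$, and $A=A_0+g\jap{x}^{-\rho}\vec\xi$ if $\beta=2$.
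Then for every gap statistic $F$, almost surely $\cD_n(F)\to0$ as $n\to\infty$.
\end{theorem}

\subsection{Discussion}

\emph{Unfolding:}
The density of the eigenvalues depends on $V_0$, $A_0$ and $\lambda$, and we do not assume that it has a limit. This is why $F$ is homogeneous.
For $p=2$ we obtain the limiting law of the ratio of adjacent gaps.
One may also divide each gap by the mean of $p$ neighbouring gaps and let $p\to\infty$ after $n\to\infty$. By the ergodicity of $\Sine_\beta$, the result is the Gaudin--Mehta spacing distribution.

\emph{The strength of the disorder:}
In Theorem~\ref{thm.high} the random potential varies on the scale of the wavelength. Heuristically, $\lambda^2k$ is the diameter of the sample divided by the mean free path.
So the theorem covers nearly transparent samples, the kinetic regime $\lambda\asymp k^{-1/2}$, and the continuous Anderson model at any fixed coupling $\lambda>0$ with a slowly varying envelope.
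The proof uses no information on transport or localisation inside the sample.

The number \eqref{eq.n} is, up to factors $n^{o(1)}$, the number of channels that can be scattered appreciably. Indeed, by Lemma~\ref{lem.count}, for each $\eta>0$ with high probability at most $n^{1+\eta}$ eigenvalues lie outside a fixed neighbourhood of $1$.

\emph{Limitations:}
The randomness is essential to the proof, and the conjecture for a given non-random chaotic scatterer is not addressed. The dimension is also essential. In the plane, a region of diameter $n$ carries about $n^2$ independent random variables, as many as there are entries in the relevant part of $S(k)$. In higher dimensions there are too few of them for the argument of Section~\ref{sec.c}.

\emph{Related work:}
Most rigorous results on the eigenvalues of $S(k)$ concern their density. See \cite{BY} for fixed energy, \cite{BP} for high energy, and \cite{GHZ,GH,In} for the semiclassical limit.
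Zelditch and Zworski \cite{ZZ} studied the Poisson pair correlation for a family of integrable surfaces.
The comparison with circular ensembles for disordered samples was made in the physics literature, for example in \cite{JP}.

For the eigenvalues of random Schr\"odinger operators, $\Sine_1$ statistics were obtained for certain long thin boxes with vanishing disorder \cite{VV} and for weak disorder on random regular graphs \cite{OA}.
Moy \cite{Moy} obtains fluctuations of GOE type for smoothed counting functions, on scales much larger than the spacing.
We know of no earlier proof of $\Sine_\beta$ statistics for the scattering matrix of a Schr\"odinger operator on Euclidean space.

\subsection{Key steps of the proof}
The plan is to find a small Gaussian invariant matrix inside $S(k)$ and then to use the relaxation of Dyson Brownian motion \cite{LSY}. For matrices with independent entries this plan is well established \cite{EY}. The work lies in extracting such a matrix from a local potential.

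In Section~\ref{sec.b} we show that, whatever happens in the core of the scatterer, scattering solutions are bounded in the outer region where the disorder is weak.
In Section~\ref{sec.c} we vary the electric potential in a distant annulus. In the first Born approximation our variations do not couple the waves that meet the core. In the second approximation they do, since these waves are first deflected by the ambient disorder.
We prove that the derivative of $S(k)$ with respect to the potential, compressed to a spectral window, is \emph{onto} the space of all real symmetric or Hermitian matrices, with a good bound for the right inverse (Lemma~\ref{lem.onto}). This is the main step, and it is where the symmetry class is decided.

In Section~\ref{sec.d} we treat the sum of a Gaussian matrix and a completely arbitrary one. In Section~\ref{sec.e} we reduce the eigenvalue problem in short arcs to such sums, choosing the length of the arcs according to the unknown local density.

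Several tools are borrowed. The bound of Lemma~\ref{lem.NCK} is of the type found by Bourgain \cite{Bo}, and its proof follows the approach of \cite{BDH}. Lemma~\ref{lem.res} is a probabilistic relative of Burq's exterior estimate \cite{Bu}. The operator $\cR_\theta$ below comes from the Birman--Schwinger principle for phase shifts \cite{SY}. The reduction to a mean-field block by a Schur complement was used for band matrices in \cite{BEYY}.

\section{Estimates outside the core of the scatterer}\label{sec.b}

\subsection{Reduction to unit energy}
From now on $k=1$, $S=S(1)$, and $n$ is the large parameter. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-\infty})$. Such statements will be uniform in all auxiliary parameters, so polynomially many of them can be combined.
We write $X\prec Y$ if $|X|\le n^\eta Y$ w.o.p.\ for each $\eta>0$. A quantity is \emph{negligible} if it is $\prec n^{-C}$ for all $C$. It is \emph{tempered} if for each $C$ there is $C'$ such that it is at most $n^{C'}$ with probability $1-O(n^{-C})$. All bounds written $o(1)$ are non-random.

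Let $\delta=10^{-4}$ and $\e=\delta/(20\rho)$. Let $V=V_0+w\xi_0$, and let $A=0$ or $A=A_0+w\vec\xi$ according as $\beta=1$ or $2$. Here
$$
w(x)=g(r_1^2+|x|^2)^{-\rho/2},\qquad\text{and we put}\qquad \tau(r)=g\,r^{1/2-\rho}.
$$

\begin{theorem}\label{thm.gen}
Fix $L\ge1$. Let $g,r_0,r_1,V_0,A_0$ depend on $n$, with $1/L\le r_1\le r_0\le Ln$. Suppose that $V_0$, $A_0$ are smooth, vanish for $|x|\ge r_0$ and have $C^1$-norms at most $n^L$. Suppose that $n^{-L}\le\tau(n)\le L$, and that either $\tau(n)\ge n^{-\e}$ or $r_0\le\sqrt n$.
Then for every gap statistic $F$ and every $\eta>0$ we have $\cD_n(F)\le\eta$ w.o.p.
\end{theorem}

Both main theorems follow by the dilation $x\mapsto kx$. In Theorem~\ref{thm.high} we get $r_0=r_1=k$, $g=\lambda k^\rho$ and $\tau(n)\asymp\min\{1,\lambda\sqrt k\}$, so we can take $\e_0=\e/2$. In Theorem~\ref{thm.fixed} nothing depends on $n$, and we apply the Borel--Cantelli lemma.

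Later we shall remove a small independent component from $\xi_0$. For this reason, \emph{in Sections~\ref{sec.b} and~\ref{sec.c} the field $\xi_0$ may be replaced by any centred Gaussian field, independent of $\vec\xi$, whose covariance operator lies between $\frac12\mathsf c$ and $\mathsf c$.} Here $\mathsf c$ is the original covariance operator, a Fourier multiplier with a positive Schwartz symbol $\mathsf c(q)$.

\subsection{The scattering matrix}
We use polar coordinates $(t,\phi)$ and call $m$ the angular momentum of $e^{im\phi}$. We identify $L^2(\mathbb S^1)$ with $\ell^2(\Z)$ so that the free waves are
$$
\Gamma^*\psi=(4\pi)^{-1/2}\sum_m\psi_mJ_m(t)e^{im\phi}.
$$
Put $W=H+\Delta$, $\cR_0=(-\Delta-1-i0)^{-1}$ and $\cR=(H-1-i0)^{-1}$. The fields and their gradients are w.o.p.\ bounded by $(n\jap x)^\eta$ for each $\eta>0$, and the potentials are almost surely short-range. Stationary scattering theory \cite{Ya} gives
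\begin{equation}\label{eq.stat}
\begin{gathered}
\cU:=\Gamma^*-\cR W\Gamma^*=\Gamma^*-\cR_0W\cU,\qquad S=I-2\pi i\,\Gamma W\cU,\\
\Im\cR_0=\pi\Gamma^*\Gamma,\qquad \Im\cR=\pi\,\cU\cU^*.
\end{gathered}
\end{equation}
We regard the eigenphases of $S$ as points of $\R/2\pi\Z$, and $|\theta|$ denotes the distance to $0$.

Fix $\nu$ with $1<2\nu<\rho$. For $r\ge2$ let
$$
\Lambda_r=(|\Delta+1|+r^{-1})^{-1/2},\qquad X_r=\jap{x/r}^{\nu}\Lambda_rL^2(\R^2).
$$
We consider potentials as maps $X_r\to X_r^*$, resolvents as maps $X_r^*\to X_r$, and $\Gamma^*$, $\cU$ as maps $\ell^2\to X_r$. All these norms, and those of $X_r$ and $X_r^*$, are denoted by $\norm{\cdot}_r$.

A function $a$ with $|\partial^\alpha a|\le C_\alpha r^{-|\alpha|}$ is a bounded multiplier on $L^2$ and on $\Lambda_r^2L^2$, hence on $\Lambda_rL^2$ and on $X_r$, uniformly in $r$. In particular, for $D\ge1$ the norms $\norm\cdot_r$ and $\norm\cdot_{Dr}$ differ at most by a factor $CD^C$, where $C=C(\rho)$.
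Let $T=\jap{x/r}^{-\nu}\cR_0\jap{x/r}^{-\nu}$. The high energy estimate for the free resolvent gives, after a dilation, $\norm T\le Cr$ and $\norm{(\Delta+1)T}\le C$, and similarly for $T^*$. By interpolation,
$$
\norm{\cR_0}_r+\norm{\Gamma^*}_r\le C.
$$

The kernel of $\cR_0$ is $\frac i4\sum_mJ_m(t_<)H_m(t_>)e^{im(\phi-\phi')}$, where $H_m=H_m^{(1)}$ and $t_<$, $t_>$ are the smaller and the larger of $t,t'$. We need two classical estimates \cite{Wa}, both of which may be differentiated in the radial variables. For $|m|\le(1-c)t$, Debye's formula reads
\begin{equation}\label{eq.debye}
\begin{gathered}
H_m(t)=\sqrt{2/\pi}\,(t^2-m^2)^{-1/4}e^{i\Phi_m(t)}(1+O(1/t)),\\
\partial_t\Phi_m=\sqrt{1-m^2/t^2},\qquad\partial_m\Phi_m=-\arccos(m/t).
\end{gathered}
\end{equation}
For $t'\le5r/2$, $|m|\ge3r$ and $t\ge4r$, both $J_m(t')$ and $t^{1/2}J_m(t')H_m(t)$ are $O(e^{-c|m|})$.

Let $\chi_r(x)=\chi_1(x/r)$ be a smooth radial cutoff, with $0\le\chi_r\le1$, equal to $0$ for $|x|\le r$ and to $1$ for $|x|\ge2r$. For $r\ge\sqrt n$ these estimates have the following consequences.
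\begin{enumerate}[(B1)]
\item $\norm{\chi_{4r}\sum_{|m|\le3r}a_mH_me^{im\phi}}_r\le C\norm a$, and the same holds with $\overline{H_m}$.
\item If $f$ is supported in $|x|\le2r$ and its $X_r^*$-norm is tempered, then the parts of $\Gamma f$ and $\chi_{4r}\cR_0f$ with angular momenta $|m|>3r$ are negligible. Hence $\norm{\chi_{4r}\cR_0f}_r\le C\norm{\Gamma f}$ up to a negligible term.
\end{enumerate}

\subsection{Estimates for potentials}

\begin{lemma}\label{lem.HS}
If $\widehat v$ is supported in $\{0.1\le|q|\le1.999\}$, then $\hs{\Lambda_rv\Lambda_r}\le C\log r\,\norm v_{L^2}$. For any vector field $a$,
$$
\hs{\Lambda_r(\nabla\cdot a+a\cdot\nabla)\Lambda_r(1-\Delta)^{-1}}^2\le C\log^2r\int(1+|q|^{-1})|\widehat a(q)|^2\dd q.
$$
\end{lemma}

\begin{proof}
Write the kernels in the momentum variables $p,p'$, fix $q=p-p'$ and integrate the squared kernel over $p'$. The region where $p$ or $p'$ is at a fixed distance from the unit circle contributes a factor $O(\log r)$.
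For $a_1,a_2\le1/2$ consider the set where $||p|^2-1|\le a_1$ and $||p'|^2-1|\le a_2$. It has area $O(\min\{a_1,a_2\})$, and on it
$$
|q|\,|p+p'|\le|q\wedge(p+p')|+a_1+a_2 .
$$
The map $p'\mapsto(|p|^2,|p'|^2)$ is at most two-to-one and has Jacobian $2|q\wedge(p+p')|$. So the integral of $|p+p'|$ over this set is at most $Ca_1a_2/|q|$. Summing over dyadic $a_1,a_2\ge1/r$ gives the second bound. It also gives the first, because there $|p+p'|^2=2|p|^2+2|p'|^2-|q|^2\ge c$ near the unit circle.
\end{proof}

We call a radius $r$ \emph{exterior} if $n^{2/3}\le r\le n^2$, $r\ge n^cr_0$ and $\tau(r)\le n^{-c}$ for a fixed $c>0$. Put $W_r=\chi_rW\chi_r$. This is $W=i(\nabla\cdot A+A\cdot\nabla)+|A|^2+V$ with the coefficients $A$, $|A|^2$, $V$ multiplied by $\chi_r^2$.

\begin{lemma}\label{lem.NCK}
If $r$ is exterior and $cr\le r'\le n^3$, then $\norm{W_{r'}}_r\prec\tau(r)(r'/r)^{2\nu-\rho}$. The contribution of $|A|^2$ is also $\prec\tau(r)^2$.
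\end{lemma}

\begin{proof}
Let $v=w\chi_{r'}^2\jap{x/r}^{2\nu}$, so that $\sqrt r\norm v_\infty\le C\tau(r)(r'/r)^{2\nu-\rho}$. The term $|A|^2$ is estimated by its supremum and $\norm{\Lambda_r}^2\le r$.
The other terms reduce to $Y=\Lambda_rv\xi_j\Lambda'$, where $\Lambda'$ is $\Lambda_r$ or $\partial_i\Lambda_r$. By Jensen's inequality it suffices to bound the moments of $Y$ for the stationary field.

The non-commutative Khintchine inequality \cite[\S9.8]{Pi} says that for a centred Gaussian operator $Y$ and $2\le p<\infty$, the Schatten norms satisfy
$$
(\E\norm Y_{\mathfrak S_p}^p)^{1/p}\le C_p\bigl(\norm{(\E YY^*)^{1/2}}_{\mathfrak S_p}+\norm{(\E Y^*Y)^{1/2}}_{\mathfrak S_p}\bigr).
$$
We have $\E YY^*=\Lambda_rv\,m_1v\Lambda_r$ and $\E Y^*Y=\Lambda'^*v\,m_2v\Lambda'$. Here $m_1$, $m_2$ are Fourier multipliers whose symbols are constant multiples of $\mathsf c*|\Lambda'|^2\le C\log r$ and $\mathsf c*\Lambda_r^2\le C\jap q^{-2}\log r$.
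The inequality $\norm{f(-i\nabla)v}_{\mathfrak S_p}\le\norm f_{L^p}\norm v_{L^p}$ bounds the right side by $C_pn^{C/p}\sqrt{r\log r}\,\norm v_\infty$ for large $p$. Now use Markov's inequality with $p$ arbitrarily large.
\end{proof}

\subsection{The resolvent and the number of eigenvalues}

\begin{lemma}\label{lem.res}
Let $r$ be exterior. Then $\norm W_r$, $\norm\cR_r$ and $\norm\cU_r$ are tempered, and
$$
\norm{\chi_r\cR\chi_r}_r\prec1,\qquad\norm{\chi_r\cU}_r\prec1.
$$
\end{lemma}

\begin{proof}
The claim for $W$ is clear, and by \eqref{eq.stat} the claims for $\cU$ follow from those for $\cR$.

1) Let $\mathbb D$ be the disc of radius $3r$ and $\cR_{\mathbb D}=1_{\mathbb D}\cR1_{\mathbb D}$. By Lemma~\ref{lem.NCK}, the operator $\cR_1=(I+\cR_0W_r)^{-1}\cR_0$ satisfies $\norm{\cR_1}_r\le C$ w.o.p. With $W'=W-W_r$ we have
$$
\cR=\cR_1-\cR_1W'\cR_1+\cR_1W'\cR W'\cR_1 .
$$
Hence $\norm\cR_r\le n^C(1+\norm{\cR_{\mathbb D}})$ w.o.p. So a bound of the same form holds for $\cR_{\mathbb D}$ and $\cR_{\mathbb D}^*$ as maps $L^2(\mathbb D)\to H^1(\mathbb D)$. Let $\Pi$ project onto the first $n^{C'}$ Neumann eigenfunctions of $\mathbb D$. For large $C'$ we obtain $\norm{\cR_{\mathbb D}}\le1+2\norm{\Pi\cR_{\mathbb D}\Pi}$. By polarisation, it now suffices to show that $\jap{\cR e,e}$ is tempered for each unit vector $e\in L^2(\mathbb D)$.

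We use spectral averaging. Take a Schwartz function $\varphi_0\ge0$ with compactly supported Fourier transform and $\varphi_0\ge1$ on $|x|\le3$. Put $\varphi=cr^{-1}\varphi_0(\cdot/r)$. For small $c$ we can write $\xi_0=\xi^\flat+y\varphi$, where $y$ is a standard normal variable independent of $\xi^\flat$.
For $\eta>0$, the function $y\mapsto\jap{(H-1-i\eta)^{-1}e,e}$ extends analytically to $\Im y<0$. There it has positive imaginary part and modulus at most $\norm{(w\varphi)^{-1/2}e}^2/|\Im y|$. So it is the Cauchy transform of a measure of mass at most $n^C$. By the weak $L^1$ inequality, its modulus exceeds $a$ with probability at most $Cn^C/a$. Let $\eta\to0$.

2) Fix $C'$ and work on the event $\norm\cR_r\le n^{C'}$. Let $\norm f_r=1$ and $u=\cR\chi_rf$. For a large fixed $j_0$ and $0\le j\le j_0$, put $t_j=4^{j-j_0}r$ and $x_j=\norm{\chi_{t_j}u}_r$. Since $u=\cR_0(\chi_rf-Wu)$ and $W$ is symmetric,
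$$
\pi\norm{\Gamma(\chi_rf-Wu)}^2=\Im\jap{u,\chi_rf}\le x_{j_0}.
$$
By Lemma~\ref{lem.NCK}, this gives $\norm{\Gamma(W-W_{t_j})u}\le C(1+x_{j_0}^{1/2})+n^{-c}x_j$, with $c$ independent of $j_0$. Write
$$
u=\cR_0(\chi_rf-W_{t_j}u)-\cR_0(W-W_{t_j})u
$$
and apply (B2) to the last term. We obtain $x_{j+1}\le C(1+x_{j_0}^{1/2}+n^{-c}x_j)$. As $x_0\le Cn^{C'}$, for $j_0>C'/c$ this yields $x_{j_0}\le C(1+x_{j_0}^{1/2})$. Thus $x_{j_0}$ is bounded by a constant depending on $C'$, and the claim follows from step 1.
\end{proof}

\begin{lemma}\label{lem.count}
Let $r$ be exterior and $\eta>0$. Then w.o.p.\ at most $7r$ eigenphases of $S$ satisfy $|\theta|\ge\tau(r)n^\eta$, and at least $rn^{-\eta}$ satisfy $|\theta|\ge\tau(r)n^{-\eta}$.
\end{lemma}

\begin{proof}
Write $\tau=\tau(r)$. We have $\norm{\Gamma W_r\cU}\prec\tau$. By (B2), $\Gamma(W-W_r)\cU$ has rank at most $7r$ up to a negligible term. This proves the first claim.

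Let $\Pi$ project onto $3r<|m|\le100r$, and let $Y$ be the part of $\Pi\Gamma W_r\Gamma^*\Pi$ which is linear in the fields. By \eqref{eq.stat}, (B2) and the last two lemmas,
$$
\norm{\Pi(S-I)\Pi+2\pi iY}\prec\tau^2,\qquad\norm Y\prec\tau .
$$
A product of two free waves has its Fourier transform in $|q|\le2$, and $\mathsf c(q)\ge c$ for $|q|\le3$. So the electric term alone gives, up to a negligible error,
$$
\E\hs Y^2\ge c\int w^2\chi_r^4\Bigl(\sum_{3r<|m|\le100r}J_m^2\Bigr)^2\dd x\ge cr\tau^2.
$$
Here the inner sum is at least $1/2$ for $20r\le t\le40r$, by \eqref{eq.debye} and $\sum_{m\in\Z}J_m^2=1$.

Next, $\jap{x/r}^{-\nu}\Gamma^*$ has norm $O(\sqrt r)$ as a map into $L^2$, and $\hs{\zeta\Gamma^*}+\hs{\zeta\nabla\Gamma^*}\le C\norm\zeta_{L^2}$. So $\hs Y$ is a $C\tau$-Lipschitz function of the fields in the $L^2$ metric. By Gaussian concentration, $\hs Y^2\ge cr\tau^2$ w.o.p. Since $\rank Y\le200r$, at least $rn^{-\eta}$ singular values of $Y$ exceed $c\tau$.
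\end{proof}

For the rest of the paper we set
$$
\vartheta=\tau(n^{1+2\e}),\qquad\cJ=\{\theta:\vartheta\le|\theta|\le\vartheta n^{4\rho\e}\},\qquad d=\vartheta n^{-\delta},\qquad N=n^{1+\delta}.
$$
Then w.o.p.
\begin{equation}\label{eq.count}
\begin{gathered}
\text{at most $N$ eigenphases satisfy $|\theta|\ge\vartheta/2$,}\\
\text{and all but $o(n)$ of $\theta_1,\dots,\theta_n$ lie in $\cJ$.}
\end{gathered}
\end{equation}
Indeed, Lemma~\ref{lem.count} with $r=n^{1+4\e}$ gives the first statement, and with $r=n^{1+\e}$ it gives $|\theta_j|\ge\vartheta$ for $j\le n$. If $\tau(n^{1-\e})\ge n^{-\e}$, the upper restriction in $\cJ$ is empty. Otherwise $r_0\le\sqrt n$, so $r=n^{1-\e}$ is exterior, and the lemma shows that at most $7n^{1-\e}$ eigenphases violate this restriction.

\section{The derivative of the scattering matrix}\label{sec.c}

\subsection{Variations of the potential}
Let $r=n^{1+4\e}$, $D=n^{\e_1}$ and $R=Dr$, where the small constant $\e_1\in(0,\e)$ is chosen below. Both $r$ and $R$ are exterior, and $R\le N$.

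Let $\bb$ be a Fourier multiplier with a smooth real radial symbol $b$, supported in $\{0.1\le|q|\le1.999\}$ and equal to $1$ on $\{0.2\le|q|\le1.99\}$. Let $\chi$, $\widetilde\chi$ be fixed smooth functions of $|x|/R$ with values in $[0,1]$. The first is supported in $[1.03,3]$ and equals $1$ on $[1.04,2]$; the second is supported in $[1,5]$ and equals $1$ on $[1.02,4]$.
Let $\cH$ be the space of real functions in $L^2(\R^2)$ with angular momenta $R\le|l|\le1.01R$. For $f\in\cH$ put
$$
h_f=w(R)^{-1}w\,\bb(\chi f),\qquad\cL(f)=\pi\,\cU^*h_f\cU ,
$$
where $w(R)$ is the value of $w$ on $|x|=R$. The derivative of $S$ in the direction $h_f$ is $-2iS\cL(f)$.

The kernel of $\bb$ is a Schwartz function. So for $\norm f\le1$, the function $(1-\widetilde\chi)h_f$ has negligible Hilbert--Schmidt norm as a map $X_R\to X_R^*$. Since $\cR$ and $\cU$ are tempered, we may and do replace $h_f$ by $\widetilde\chi h_f$ in all estimates. By Lemmas~\ref{lem.HS} and~\ref{lem.res},
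\begin{equation}\label{eq.upper}
\norm{\widetilde\chi h_f}_{\mathrm{HS}(X_R,X_R^*)}\le C\log R\,\norm f,\qquad\sup_{\norm f=1}\hs{\cL(f)}\prec1.
\end{equation}

Let $(\mathcal Ca)_m=(-1)^m\overline{a_{-m}}$. If $\beta=1$, complex conjugation preserves the equation $Hu=u$, and so $\mathcal CS\mathcal C=S^{-1}$. If $S\psi=e^{i\theta}\psi$, the asymptotics of $\cU\psi$ at infinity is that of
$$
(4\pi)^{-1/2}\sum_me^{i\theta/2}\psi_m\Re(e^{i\theta/2}H_m)e^{im\phi}.
$$
So $\cU\psi$ is real exactly when $e^{i\theta/2}\psi$ is fixed by $\mathcal C$, and $S$ has an orthonormal eigenbasis with this property. When $\beta=1$, ``Hermitian'' for an operator on a spectral subspace of $S$ will always mean real symmetric in such a basis. The operators $\cL(f)$ are of this kind.

\begin{lemma}\label{lem.onto}
Let $\theta\in\cJ$, and let $P_*$ be the spectral projection of $S$ for the eigenphases within distance $d$ of $\theta$. Then w.o.p., for all Hermitian $Q$ on $\Ran P_*$,
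$$
\sup_{f\in\cH,\ \norm f=1}|\Tr Q\cL(f)|\ge n^{-\delta}\hs Q .
$$
Equivalently, $f\mapsto P_*\cL(f)P_*$ has a linear right inverse of norm at most $n^\delta$ on the Hermitian operators with the Hilbert--Schmidt norm.
\end{lemma}

The proof takes the rest of this section.

\subsection{The second Born approximation}
Put
$$
\kappa=\frac{\tau(r)}{|\sin(\theta/2)|},\qquad\kappa_1=\frac{\tau(R)}{|\sin(\theta/2)|}=\kappa D^{1/2-\rho}.
$$
Then $n^{-6\rho\e}\le\kappa\le\pi n^{-\e}$ and $\kappa_1\ge n^{-7\rho\e}$. Let $\cR_\theta=\Re\cR_0+\pi\cot(\theta/2)\Gamma^*\Gamma$. Its norms are $O(1/|\sin(\theta/2)|)$, and it has the real kernel
\begin{equation}\label{eq.Rtheta}
\cR_\theta(x,y)=\frac1{4\sin(\theta/2)}\sum_mJ_m(t_<)Z_m(t_>)e^{im(\phi-\phi')},\qquad Z_m=\Re(e^{i\theta/2}H_m).
\end{equation}
Define $\cE a=(4\pi)^{-1/2}\sum_{|m|\le3r}a_mZ_m(t)e^{im\phi}$. Let $\Pi_0$ project onto $|m|\le3r$, and put $T=\Pi_0S^{1/2}P_*$, with the branch of the root close to $e^{i\theta/2}$. Finally, let $D_1=D^{1/10}$, and let $W^\circ=W^\circ(\xi)$ be the part of $W_{R/10}-W_{D_1R}$ which is linear in the fields. Here $\xi$ stands for $\xi_0$ if $\beta=1$ and for $(\xi_0,\vec\xi)$ if $\beta=2$.

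\begin{lemma}\label{lem.born}
We have $\norm{T-S^{1/2}P_*}\prec\kappa$ and, with $C=C(\rho)$,
$$
\sup_{\norm f=1}\bigl\|P_*\cL(f)P_*+2\pi\,T^*\Re(\cE^*\widetilde\chi h_f\cR_\theta W^\circ\cE)T\bigr\|_{\mathrm{HS}}\prec D^C\kappa^2+\kappa_1D_1^{2\nu-\rho}.
$$
\end{lemma}

\begin{proof}
Let $\psi\in\Ran P_*$ be a unit vector and $u=\cU\psi$. All bounds below hold simultaneously for all such $\psi$. From \eqref{eq.stat} and $2\pi i/(e^{i\theta}-1)=\pi\cot(\theta/2)-i\pi$ we get
\begin{equation}\label{eq.u}
u=-\cR_\theta Wu+\Gamma^*\psi',\qquad\psi'=\frac{e^{i\theta}-S}{e^{i\theta}-1}\psi,\qquad\norm{\psi'}\le2n^{-\delta}\le\kappa^2.
\end{equation}
Split $W=(W-W_r)+W_r$. By Lemmas~\ref{lem.NCK} and~\ref{lem.res}, $\norm{\cR_\theta W_ru}_r\prec\kappa$. By \eqref{eq.Rtheta} and (B2), for $|x|\ge4r$ the function $-\cR_\theta(W-W_r)u$ equals $\cE a$ up to a negligible term, where
$$
a=-\frac{\pi}{\sin(\theta/2)}\Pi_0\Gamma(W-W_r)u .
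$$
By (B2) the projection $\Pi_0$ can be dropped here. Since $-2\pi i\Gamma Wu=(S-I)\psi$, we get $\norm{a-S^{1/2}\psi}\prec\kappa$. This proves the first claim, and also
\begin{equation}\label{eq.first}
\norm{\chi_{4r}(u-\cE T\psi)}_r\prec\kappa .
\end{equation}

Let $\Pi_1$ project onto $|m|>R/3$. Now split $W$ in \eqref{eq.u} at the radius $R/10$. By (B2), the inner part contributes negligibly to $\chi_{R/2}\Pi_1u$. In the outer part we replace $u$ by $\cE T\psi$ using \eqref{eq.first}, and $W_{R/10}$ by $W^\circ$ using Lemma~\ref{lem.NCK}. The result is
$$
\norm{\chi_{R/2}\Pi_1(u+\cR_\theta W^\circ\cE T\psi)}_R\prec D^C\kappa^2+\kappa_1D_1^{2\nu-\rho}.
$$
Also, by \eqref{eq.first}, both $\chi_{R/2}\Pi_1u$ and $\chi_{R/2}((I-\Pi_1)u-\cE T\psi)$ have $X_R$-norm $\prec D^C\kappa$.

Insert $I=\Pi_1+(I-\Pi_1)$ on both sides of $h_f$ in $\cL(f)$. As $h_f$ has angular momenta $|l|\ge R$, we have $(I-\Pi_1)h_f(I-\Pi_1)=0$ and $\cE^*\widetilde\chi h_f\Pi_1=\cE^*\widetilde\chi h_f$. The claim now follows from the last estimates and \eqref{eq.upper}.
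\end{proof}

\subsection{Two estimates for the Born term}
Let $Q$ be a self-adjoint matrix on $\Ran\Pi_0$. If $\beta=1$, we assume that it commutes with $\mathcal C$. Consider the real bilinear form
$$
\cB_Q(f,\zeta)=\Re\Tr\bigl(Q\cE^*\widetilde\chi h_f\cR_\theta W^\circ(\zeta)\cE\bigr).
$$

\begin{lemma}\label{lem.op}
$|\cB_Q(f,\zeta)|\le CD_1^{3/2}(\log R)^2\kappa_1R^{-1/2}\norm Q\,\norm f\,\norm\zeta_{L^2}$.
\end{lemma}

\begin{proof}
We can insert the projection $\Pi_2$ onto $R/2\le|m|\le2R$ in front of $W^\circ$. Note that $w(R)/|\sin(\theta/2)|\asymp\kappa_1R^{-1/2}$. By \eqref{eq.upper} it therefore suffices to show that $\Pi_2W^\circ(\zeta)\cE:\ell^2\to X_R^*$ has Hilbert--Schmidt norm at most $CD_1^{3/2}w(R)\log R\,\norm\zeta_{L^2}$.

As in (B1), the operator $\Lambda_R^{-1}(1-\Delta)\jap{x/R}^{-\nu}\chi_{R/20}\cE$ is bounded. So we must estimate
$$
\hs{\Lambda_R\Pi_2\,Y\,\Pi_0\Lambda_R(1-\Delta)^{-1}}\quad\text{for}\quad Y=v\quad\text{and}\quad Y=\nabla\cdot a+a\cdot\nabla,
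$$
where $v$ and $a$ are supported in $|x|\le2D_1R$ and have $L^2$-norms at most $Cw(R)\norm\zeta_{L^2}$.

In the second case only the angular momenta $|l|\ge R/4$ of the components of $a$ contribute. Since $|J_l(t)|\le(et/2|l|)^{|l|}$, the Fourier transform of this part of $a$ is $O(e^{-cR})\norm a_{L^2}$ on $|q|\le1/(100D_1)$. Lemma~\ref{lem.HS} gives the bound $CD_1^{1/2}\log R\,\norm a_{L^2}$.

In the first case, passing from $v$ to $\partial_\phi v+v\partial_\phi$ (as operators) multiplies the block between angular momenta $m$ and $m'$ by $i(m+m')$. Here $|m+m'|\ge R/4$. The new operator is of the second kind, with $a=x^\perp v$. So this case costs an extra factor $CD_1$.
\end{proof}

\begin{lemma}\label{lem.var}
$\E\norm{\cB_Q(\cdot,\xi)}_{\cH^*}^2\ge c\,\kappa_1^2\hs Q^2$.
\end{lemma}

\begin{proof}
1) Write $Q=Q_++iQ_-$, where $Q_\pm$ commute with $\mathcal C$. Then $\hs Q^2=\hs{Q_+}^2+\hs{Q_-}^2$, and $Q_-=0$ if $\beta=1$. The kernels $Q_\pm(y,x)$ of $\cE Q_\pm\cE^*$ are real. Therefore
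$$
\cB_Q(f,\zeta)=\iint(\bb\chi f)(x)\bigl(k_0(x,y)\zeta_0(y)+\vec k(x,y)\cdot\vec\zeta(y)\bigr)\dd x\,\dd y,
$$
$$
k_0=\omega\,\cR_\theta\,Q_+,\qquad\vec k=\omega\,(Q_-\nabla_y\cR_\theta-\cR_\theta\nabla_yQ_-).
$$
These are pointwise products of kernels, and $\omega$ is a product of radial weights, equal to $w(x)w(y)/w(R)$ on the set
$$
\Sigma=\{1.02R\le t,t'\le4R\}.
$$
Each covariance operator is at least $c\,\bb\chi^2\bb$. So the expectation in question is bounded below by $c$ times the sum of the squared $L^2$-norms of $(\chi\bb\otimes\chi\bb)k_0$ and $(\chi\bb\otimes\chi\bb)\vec k$, both restricted to the angular momenta $R\le l\le1.01R$ in $x$.

Consider $k_0$. For fixed $l$ and $j$, its component proportional to $e^{il\phi-i(l-j)\phi'}$ has the radial part
\begin{equation}\label{eq.comp}
\frac{\omega}{16\pi\sin(\theta/2)}\sum_m(Q_+)_{m+j,m}\Psi_m,\qquad\Psi_m=Z_m(t)Z_{m+j}(t')J_{m+l}(t_<)Z_{m+l}(t_>).
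\end{equation}
Different components stay orthogonal under $\chi\bb\otimes\chi\bb$. By \eqref{eq.debye}, on $\Sigma$ the function $\Psi_m$ is, up to $O(R^{-3})$, a sum of sixteen terms
\begin{equation}\label{eq.16}
c_\pm\,a_m(t,t')\exp i\bigl(\pm\Phi_m(t)\pm\Phi_{m+l}(t)\pm\Phi_{m+j}(t')\pm\Phi_{m+l}(t')\bigr).
\end{equation}
Here $a_m\asymp R^{-2}$ is the product of the four amplitudes in \eqref{eq.debye}. The factor $c_\pm$ has modulus $1/16$. It depends on $\theta$, on the four signs and on the sign of $t-t'$, but not on $m$.
Put $\alpha(t)=\arccos(l/t)$. On $\Sigma$ we have $0.13<\sin\alpha<0.97$.

2) We remove the multipliers $\bb$. Up to negligible errors we may first cut the kernel off smoothly to $\Sigma$. If we include the angular factor, the gradient in $x$ of the phase in \eqref{eq.16} has squared length $2\pm2\sin\alpha+o(1)$. So it lies where $b=1$, and the same holds in $y$.
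If $b(\nabla\Phi)=1$ and $|\nabla^2\Phi|\le C/R$ on a $cR$-neighbourhood of the support of an amplitude $a$, then Taylor's formula gives
$$
|(I-\bb)(ae^{i\Phi})(x)|\le C\int|\check b(z)|\bigl(|a(x)-a(x-z)|+|a(x)||z|^2/R\bigr)\dd z .
$$
Our amplitudes vary on the scale $R$, apart from one jump at $t=t'$. So the removal of $\bb\otimes\bb$ changes each term $\omega\Psi_me^{il\phi-i(l-j)\phi'}$ by $O(w(R)R^{-1/2})$ in $L^2(\R^4)$. There are $O(r)$ values of $m$. By the Cauchy--Schwarz inequality, a linear combination of these terms with a unit vector of coefficients changes by $O(w(R)D^{-1/2})$.

3) We show that the Gram matrix $\mathcal G$ of the functions $w(R)^{-1}(\chi\otimes\chi)\,\omega\Psi_m$ in $L^2(\R^4)$ is bounded below.
The four radial frequencies $\pm1\pm\sin\alpha$ are separated from each other. So two terms \eqref{eq.16} with different signs contribute $O(1/R)$ to an entry of $\mathcal G$, by one integration by parts in $t$ or $t'$ on each side of the jump. Together with the errors in \eqref{eq.debye}, this contributes $O(r/R)$ to the norm of $\mathcal G$.

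For equal signs the factors $c_\pm$ enter only through their modulus. The sum of these contributions to $\mathcal G_{mm'}$ is a product of two integrals, in $t$ and in $t'$. The first is the integral of
$$
\cos(\Phi_m-\Phi_{m'})\cos(\Phi_{m+l}-\Phi_{m'+l})
$$
against a smooth weight, and the second is similar. Let $s=m-m'$. By \eqref{eq.debye},
$$
\Phi_m-\Phi_{m'}=-s\bigl(\pi/2+O(1/D)\bigr),\qquad\Phi_{m+l}-\Phi_{m'+l}=-s\bigl(\alpha+O(1/D)\bigr),
$$
where the errors are estimated in $C^3$ as functions of $\alpha$. The weight is independent of $m,m'$ up to a factor $1+O(1/D)$. Take $\alpha$ as the variable of integration. Each integral is $O(\jap s^{-2})$ by two integrations by parts. So the product equals
$$
\cos^2(\pi s/2)\Bigl(\int p(\alpha)e^{is\alpha}\dd\alpha\Bigr)^2+O\bigl(\min\{\jap s/D,\jap s^{-2}\}\bigr).
$$
Here $p\ge0$ is a smooth even function, and $p\ge c$ for $0.3\le|\alpha|\le1$ because $\chi=1$ at the corresponding radii.

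The error matrix has norm $o(1)$ by the Schur test. The main term is a Toeplitz matrix. Its symbol is a positive multiple of $(p*p)(\varphi)+(p*p)(\varphi+\pi)$, $\varphi\in\R/2\pi\Z$. We have $p*p\ge c$ on $[-\pi/2,\pi/2]$, so the symbol is bounded below. Hence $\mathcal G\ge c$.

4) Sum over $j$ and over the $\asymp R$ values of $l$. We find that $k_0$ contributes at least
$$
cRw(R)^2\sin^{-2}(\theta/2)\hs{Q_+}^2\ge c\kappa_1^2\hs{Q_+}^2 .
$$
The Cartesian components of $\vec k$ are sums of terms with the same phases and with amplitudes of the same kind, so step 2 applies to them. After this we keep only the tangential component of $\vec k$. It has the form \eqref{eq.comp}, with $Q_-$ in place of $Q_+$ and with the extra factor $-i(2m+j+l)/t'$. The number $(2m+j+l)/R\asymp1$ can be absorbed in the coefficients, and $R/t'$ in the weight. Step 3 applies, now with two weights $p$ having the same properties. This gives the contribution $c\kappa_1^2\hs{Q_-}^2$.
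\end{proof}

\subsection{Proof of Lemma~\ref{lem.onto}}
We need a lower bound for all $Q$ simultaneously, because $P_*$ depends on the fields. We use the following case of \cite[Theorem~3.1]{KMR}, combined with Dudley's entropy bound.

\begin{proposition}[\cite{KMR}]\label{prop.KMR}
There is an absolute constant $c>0$ with the following property. Let $\mathcal A$ be a set of matrices of Hilbert--Schmidt norm $1$ and operator norm at most $a$. Let $\mathcal N(u)$ be its covering numbers in the operator norm, and let $\gamma$ be a standard Gaussian vector. If $a+\int_0^a\sqrt{\log\mathcal N(u)}\,\dd u\le c$, then $\inf_{Y\in\mathcal A}\norm{Y\gamma}\ge1/2$ with probability at least $1-2e^{-c/a^2}$.
\end{proposition}

By approximation, this extends to finite-dimensional families of Hilbert--Schmidt operators.
Represent $\xi$ as the image of white noise $\gamma$ under a bounded operator. Then $\cB_Q(\cdot,\xi)=Y_Q\gamma$, with $Y_Q$ linear in $Q$. Let $\mathcal A=\{Y_Q:\hs{Y_Q}=1\}$. By Lemma~\ref{lem.var}, $\hs Q\le C/\kappa_1$ on this set.

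Consider the Hilbert--Schmidt unit ball of self-adjoint matrices of size $O(r)$. The logarithms of its covering numbers in the operator norm are at most $C\min\{r/u^2,\,r^2\log(3/u)\}$, by the dual Sudakov inequality \cite[\S3.3]{LT} and by volume. So its entropy integral is $O(\sqrt r\log r)$.
By Lemma~\ref{lem.op}, the entropy integral of $\mathcal A$ is at most $CD_1^{3/2}D^{-1/2}\log^3R=o(1)$, and we can take $a=R^{-1/3}$. Thus w.o.p.
$$
\norm{\cB_Q(\cdot,\xi)}_{\cH^*}\ge c\,\kappa_1\hs Q\quad\text{for all }Q.
$$

Given a Hermitian $Q$ on $\Ran P_*$, apply this to $TQT^*$. This matrix commutes with $\mathcal C$ if $\beta=1$, and $\hs{TQT^*}\ge\frac12\hs Q$.
Choose $\e_1$ so small that $D^{C+\rho}\le n^{\e/2}$, with $C$ from Lemma~\ref{lem.born}. Then the error in that lemma is $o(\kappa_1)$ w.o.p. Since $\kappa_1\ge n^{-7\rho\e}$ and $\delta=20\rho\e$, the lemma follows. \qed

\section{Gaussian matrices with an arbitrary mean}\label{sec.d}

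In this section the large parameter in ``w.o.p.'' and $\prec$ is the size $M$ of the matrices. By a \emph{Gaussian matrix} we mean a GOE ($\beta=1$) or GUE ($\beta=2$) matrix whose off-diagonal entries have variance $1$. Other matrices are of the same symmetry class.
Convergence of point processes means vague convergence of all correlation measures. When the limit is $\Sine_\beta$, it implies convergence in law and uniform integrability of the number of points in a bounded interval.

\begin{proposition}[{\cite[Theorem~2.2 and the remark after it]{LSY}}]\label{prop.LSY}
Fix $c,C>0$. Let $B$ be a non-random $m\times m$ matrix with $\norm B\le m^C$, and put $u(z)=m^{-1}\Tr(B-z)^{-1}$. Suppose that $c\le\Im u(z)\le C$ for $|\Re z|\le E_*$ and $\eta_*\le\Im z\le10$, where $m^{c-1}\le\eta_*\le m^{-c}$ and $E_*\le m^{-c}$. Let $m^c\eta_*\le t\le m^{-c}E_*^2$. Let $u_t$ be the solution of $u_t(z)=u(z+tu_t(z))$ with $\Im u_t>0$. Then, for a Gaussian matrix $G$, the eigenvalues of $B+\sqrt{t/m}\,G$, multiplied by $m\Im u_t(i0)/\pi$, converge to $\Sine_\beta$ as $m\to\infty$.
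\end{proposition}

We cannot check such hypotheses for the matrices that arise from $S$. The next lemma needs none.

\begin{lemma}\label{lem.rmt}
Let $B$ be any non-random $M\times M$ matrix, let $G$ be a Gaussian matrix, and let $x_i$ be the eigenvalues of $B+G$. There is a number $0<\varrho=\varrho(B)\le\sqrt M/\pi$ such that, uniformly in $B$ as $M\to\infty$:
\begin{enumerate}[\rm (i)]
\item w.o.p.\ at most $4M^{0.01}$ eigenvalues satisfy $|x_i|\le M^{0.01}/(\pi\varrho)$;
\item if $\varrho\ge M^{0.49}$, the process $\{\varrho x_i\}$ converges to $\Sine_\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
1) Let $G_t$ be the matrix Brownian motion with $G_1=G$, and put $g_t(z)=\Tr(B+G_t-z)^{-1}$. Let $\mathfrak g_t$ be the free convolution, defined by $\mathfrak g_t(z)=g_0(\omega)$ with $\omega=z+t\mathfrak g_t(z)$. If $b_j$ are the eigenvalues of $B$, taking imaginary parts gives $t\sum|b_j-\omega|^{-2}\le1$. Hence $|\mathfrak g_t|\le\sqrt{M/t}$ and
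$$
\Re(1-tg_0'(\omega))\ge2t\sum_j\frac{(\Im\omega)^2}{|b_j-\omega|^4}\ge\frac{2t}M(\Im\mathfrak g_t)^2 .
$$
Since $\mathfrak g_t'=g_0'/(1-tg_0')$, the function $(\Im\mathfrak g_t)^3$ is $6M$-Lipschitz for $1/2\le t\le1$. This estimate is due to Biane \cite{Bi}.

2) We claim that for $1/2\le t\le1$,
\begin{equation}\label{eq.ll}
|g_t(z)-\mathfrak g_t(z)|\prec1/\Im z\qquad\text{if}\quad\Im z\,\Im\mathfrak g_t(z)\ge M^{0.01}.
\end{equation}
We follow the characteristics, as in \cite{HL,SW}. For $0\le u\le t$ put $z_u=\omega-ug_0(\omega)$, $\eta_u=\Im z_u$ and $e_u=g_u(z_u)-g_0(\omega)$. Let $y=\Im g_0(\omega)$. By It\^o's formula,
$$
\dd e_u=\bigl(g_u'(z_u)e_u+\tfrac{2-\beta}2g_u''(z_u)\bigr)\dd u+\dd\mathcal M_u,\qquad e_0=0,
$$
where $\mathcal M$ is a martingale. Stop the process when $|e_u|=y/\log M$. Until then, $|g_u'|\le(1+1/\log M)y/\eta_u$, $|g_u''|\le Cy/\eta_u^2$ and $\dd\jap{\mathcal M}_u\le Cy\eta_u^{-3}\dd u$.
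We have $\dd\eta_u=-y\,\dd u$ and $\eta_0/\eta_t\le1+y^2\le3M$. So $\mathcal M_u$ and the integral of $g''$ up to time $u$ are $\prec1/\eta_u$, simultaneously for all $u$. Gronwall's inequality gives $|e_u|\prec1/\eta_u\le yM^{-0.01}$. So w.o.p.\ the process is not stopped, and \eqref{eq.ll} follows.

The function $\eta\Im\mathfrak g_1(i\eta)$ increases from $0$ to $M$. Define $\widehat\eta$ and $\varrho$ by
$$
\widehat\eta\,\Im\mathfrak g_1(i\widehat\eta)=M^{0.01},\qquad\pi\varrho=\Im\mathfrak g_1(i\widehat\eta).
$$
The number of eigenvalues in $[-\widehat\eta,\widehat\eta]$ is at most $2\widehat\eta\Im g_1(i\widehat\eta)$. This proves (i).

3) Let $\varrho\ge M^{0.49}$. Put $s=\varrho^{-0.95}$ and $a=M^{1/3}$. Write $B+G=B'+sG'$, where $B'=B+G_{1-s^2}$ and $G'$ is an independent Gaussian matrix. The function $\mathfrak g_{1-s^2}$ takes the value $\mathfrak g_1(i\widehat\eta)$ at the point $i\widehat\eta+s^2\mathfrak g_1(i\widehat\eta)=o(1)$. Since $Ma=o(\varrho^3)$, steps 1 and 2 show that w.o.p.
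\begin{equation}\label{eq.flat}
\Im\Tr(B'-z)^{-1}=(1+o(1))\pi\varrho\qquad\text{for}\quad|z|\le20a,\quad\Im z\ge s .
\end{equation}
Fix such a $B'$. By comparison with the Poisson kernel, each interval $I\subset[-2a,2a]$ with $|I|\ge Cs$ contains $\asymp\varrho|I|$ eigenvalues of $B'$.

Work in an eigenbasis of $B'$, and split $X=B'+sG'$ into blocks. The first block corresponds to the $m\asymp a\varrho$ eigenvalues of $B'$ in $[-a,a]$. W.o.p.\ $\norm{sG'}\le3s\sqrt M=o(a)$. So for $|E|\le1$ the operator
$$
\Sigma(E)=s^2G'_{12}(X_{22}-E)^{-1}G'_{21}
$$
is well defined and has derivative $o(1)$. By the Schur complement formula, the eigenvalues of $X$ near $0$ are, up to factors $1+o(1)$, those of $B''+sG'_{11}$. Here $B''=B'_{11}-\Sigma(0)$ is independent of $G'_{11}$.

4) Write $\Sigma(0)=c_0+Z$, where $c_0=s^2\Tr X_{22}^{-1}=O(s^2M/a)=o(1)$. Given $X_{22}$, the entries of $Z$ are centred Gaussian quadratic forms, so $|Z_{ij}|\prec s^2\sqrt M/a$.
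Let $z$ be as in \eqref{eq.flat} and $\Omega=|B'_{11}-c_0-z|^{-1/2}$. Then $\Tr\Omega^2\le C\varrho\log M$ and
$$
\hs{\Omega Z\Omega}\prec s^2\varrho\sqrt M/a\le M^{-1/4}.
$$
By the resolvent expansion, $\Tr(B''-z)^{-1}=\Tr(B'_{11}-c_0-z)^{-1}+o(\varrho)$.

It follows that $\Im\Tr(B''-z)^{-1}\asymp\varrho$ for $|\Re z|\le a/2$ and $Cs\le\Im z\le10a$. If in addition $|z|\le1$, it equals $(1+o(1))\pi\varrho$, because the eigenvalues outside $[-a,a]$ contribute $O(M/a^2)=o(\varrho)$ to \eqref{eq.flat}.

Apply Proposition~\ref{prop.LSY} to $B''/a$, with
$$
\eta_*=Cs/a\asymp\varrho^{0.05}/m,\qquad t=ms^2/a^2\asymp\varrho^{0.1}/m,\qquad E_*=m^{-0.1}.
$$
As in step 1, the point $\omega=tu_t(i0)$ satisfies $|\omega|\le\sqrt t\le1/a$ and $tm^{-1}\Tr|B''/a-\omega|^{-2}\le1$. The latter inequality forces $\Im\omega\ge ct$. Hence $m\Im u_t(i0)=m\Im u(\omega)=(1+o(1))\pi a\varrho$. This proves (ii).
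\end{proof}

\section{Proof of Theorem~\ref{thm.gen}}\label{sec.e}

\subsection{Splitting off a weak potential}
Let $n^{-C}\le\sigma\le\vartheta n^{-3/4}$, and let $\gamma$ be white noise on $\cH$. The field $\bb\chi\gamma$ has covariance at most $\bb^2\le C\mathsf c$, and $\sigma=o(w(R))$. So, on an enlarged probability space,
$$
H=H'+\sigma h_\gamma,
$$
where $H'$ is independent of $\gamma$ and satisfies the assumptions of Sections~\ref{sec.b} and~\ref{sec.c}.

Let $S'=e^{i\Theta'}$ be the scattering matrix of $H'$. From now on $\cR$, $\cU$, $\cL$ and $P_*$ refer to $H'$. We condition on $H'$. We assume that it satisfies the conclusions of Lemma~\ref{lem.res}, \eqref{eq.count} and \eqref{eq.upper}, and those of Lemma~\ref{lem.onto} for all $\theta$ in a $d/8$-net of $\cJ$.

The chain rule for scattering matrices gives
$$
S=S'\bigl(I-2\pi i\sigma\,\cU^*h_\gamma(I+\sigma\cR h_\gamma)^{-1}\cU\bigr).
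$$
Since $\Im\cR=\pi\cU\cU^*$, this can be written as
\begin{equation}\label{eq.K}
S=S'\,\frac{I-iK}{I+iK},\qquad K=K(\gamma)=\pi\sigma\,\cU^*h_\gamma\bigl(I+\sigma(\Re\cR)h_\gamma\bigr)^{-1}\cU .
\end{equation}
The proof of Lemma~\ref{lem.NCK} gives $\norm{h_\gamma}_R\prec\sqrt R$. By Lemma~\ref{lem.res}, the Neumann series converges and
\begin{equation}\label{eq.K2}
K=\sigma\cL(\gamma)+K_2(\gamma),\qquad\norm{\cL(\gamma)}\prec\sqrt N,\qquad\norm{K_2(\gamma)}\prec\sigma^2N .
\end{equation}
The same bounds hold for any centred Gaussian $\gamma^\flat$ with covariance at most $I$. Comparing the two series and using \eqref{eq.upper}, we also get
\begin{equation}\label{eq.K3}
\norm{K_2(\gamma)-K_2(\gamma^\flat)}\prec\sigma^2\sqrt N\,\norm{\gamma-\gamma^\flat}.
\end{equation}

Let $\mu(\theta,t)$ and $\mu'(\theta,t)$ be the numbers of eigenphases of $S$ and $S'$ in $[\theta-t,\theta+t]$. Consider parameters $\ell$, $M$ such that
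\begin{equation}\label{eq.par}
n^{1/20}\le M\le N,\qquad\ell\le\vartheta Mn^{-1-3\delta},\qquad\sigma\le\ell M^{-1/2}n^{-\delta}.
\end{equation}
These imply $\ell\le dn^{-\delta}$ and $\sigma^2N\le\ell d\,n^{-3\delta}$. Call $\theta_0\in\cJ$ \emph{$(\ell,M)$-regular} if $\mu'(\theta_0,t)\le Mt/\ell$ for all $\ell\le t\le2d$.

For such a point, let $P$ be the spectral projection of $S'$ for $[\theta_0-8\ell,\theta_0+8\ell]$; its rank is at most $8M$. For $|\theta-\theta_0|\le6\ell$ put
$$
C_\theta=(I-P)\cot\frac{\Theta'-\theta}2,\qquad\Xi=(I-C_\theta K)^{-1}P,\qquad Y(\theta)=P\tan\frac{\Theta'-\theta}2-PK\Xi .
$$
We regard $Y(\theta)$ as a Hermitian operator on $\Ran P$.

\begin{lemma}\label{lem.schur}
Assume \eqref{eq.par}, and let $\theta_0$ be $(\ell,M)$-regular. Then w.o.p., for all $|\theta-\theta_0|\le6\ell$, the multiplicity of $\theta$ as an eigenphase of $S$ equals $\dim\ker Y(\theta)$, and
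$$
\norm{PK\Xi}=o(\ell),\qquad\norm{Y'(\theta)+1/2}=o(1).
$$
In particular, $\mu(\theta_0,6\ell)\le\rank P$ and $\mu(\theta_0,2\ell)\ge\mu'(\theta_0,\ell)$.
\end{lemma}

\begin{proof}
Let $\Omega=(|\Theta'-\theta_0|+\ell)^{-1/2}$. We claim that
\begin{equation}\label{eq.OKO}
\norm{\Omega K\Omega}\prec n^{-\delta}.
\end{equation}
Take a window $P_*$ centred within $d/2$ of $\theta_0$. By regularity, $\hs{\Omega P_*}^2\prec M/\ell$. By \eqref{eq.upper}, the covariance of $P_*\cL(\gamma)P_*$ is at most $n^{o(1)}$ times that of a Gaussian matrix. Chevet's inequality \cite[\S3.3]{LT} and Gaussian concentration give
$$
\sigma\norm{\Omega P_*\cL(\gamma)P_*\Omega}\prec\sigma\norm\Omega\,\hs{\Omega P_*}\prec\sigma\sqrt M/\ell\le n^{-\delta}.
$$
By \eqref{eq.K2}, the other blocks of $\sigma\cL(\gamma)$ contribute $\prec\sigma\sqrt{N/(\ell d)}$, and $K_2$ contributes $\prec\sigma^2N/\ell$. This proves \eqref{eq.OKO}.

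We have $|C_\theta|\le C\Omega^2$ and $\norm{\Omega^{-1}P}\le3\sqrt\ell$. So the Neumann series for $\Xi$ converges, and
\begin{equation}\label{eq.Xi}
\norm{\Omega^{-1}(\Xi-P)}=o(\sqrt\ell),\qquad\norm{\Omega K\Xi}=o(\sqrt\ell).
\end{equation}
This bounds $PK\Xi$. The derivative of $PK\Xi$ in $\theta$ is $(K\Xi)^*(\partial_\theta C_\theta)K\Xi$. It is $o(1)$, because $|\partial_\theta C_\theta|\le C\Omega^2/\ell$.

By \eqref{eq.K}, $(I+iK)v$ is an eigenvector of $S$ with eigenvalue $e^{i\theta}$ if and only if
$$
(S'-e^{i\theta})v=i(S'+e^{i\theta})Kv .
$$
The component of this equation in $\Ran(I-P)$ says that $v=\Xi Pv$. The other component then says that $Y(\theta)Pv=0$. The last assertions follow because each ordered eigenvalue of $Y(\theta)$ decreases with slope $-1/2+o(1)$.
\end{proof}

\begin{lemma}\label{lem.gauss}
Assume \eqref{eq.par} and $M^4\ell\le dn^{-3\delta}$, and put $s=\sigma n^{-\delta}/2$. Take at most $M$ points which are $(\ell,M)$-regular, lie in an arc of length $d/4$, and are at least $M^2\ell$ apart. Let $P_i$, $Y_i$ be the corresponding operators.
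Then there are independent Gaussian matrices $G_i$ on $\Ran P_i$, and Hermitian-valued functions $Y_i^\flat$ which are jointly independent of all the $G_i$, such that w.o.p.
$$
\sup_\theta\norm{Y_i(\theta)-Y_i^\flat(\theta)-sG_i}=o(s/\sqrt M).
$$
\end{lemma}

\begin{proof}
Take one window $P_*$ centred within $d/2$ of all the points. Let $\mathcal I$ be the right inverse from Lemma~\ref{lem.onto}, and put $f=-\frac12n^{-\delta}\mathcal I(\bigoplus_iG_i)$. The covariance of $f$ is at most $I$. So we can realise $\gamma=\gamma^\flat+f$, with $\gamma^\flat$ Gaussian and independent of the $G_i$. Define $Y_i^\flat$ from $K(\gamma^\flat)$ in the same way as $Y_i$ is defined from $K(\gamma)$.

We have $\norm f\prec M^{3/2}$. By \eqref{eq.upper} and \eqref{eq.K3},
$$
K(\gamma)-K(\gamma^\flat)=-s\bigoplus_iG_i+E_1+E_2,
$$
$$
P_*E_1P_*=0,\qquad\norm{E_1}\prec\sigma M^{3/2},\qquad\norm{E_2}\prec\sigma^2\sqrt NM^{3/2}.
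$$

Fix $i$. Since $C_\theta P_i=0$, adding $sG_i$ to $K$ does not change $\Xi$, and it changes $Y_i$ by exactly $-sG_i$. Join $K(\gamma)+sG_i$ to $K(\gamma^\flat)$ by a segment. The bound \eqref{eq.OKO} holds at its ends, hence along it, and so does \eqref{eq.Xi}.
The derivative of $PK\Xi$ with respect to $K$ in a direction $E$ is $\Xi^*E\Xi$. By \eqref{eq.Xi},
$$
\norm\Xi\le2,\qquad\norm{(I-P_*)\Xi}\le\sqrt{\ell/d},\qquad\Bigl\|\sum_{j\ne i}P_j\Xi\Bigr\|\le1/M .
$$
So the blocks $G_j$ with $j\ne i$ contribute $\prec sM^{-3/2}$. The terms $E_1$ and $E_2$ contribute
$$
\prec\sigma M^{3/2}\sqrt{\ell/d}\le2sM^{-1/2}n^{-\delta/2}.\qedhere
$$
\end{proof}

In the setting of Lemma~\ref{lem.gauss}, let $\theta$ be within $2\ell$ of one of the points, and let $x_j$ be the eigenvalues of $Y_i^\flat(\theta)/s+G_i$. By the two lemmas, w.o.p.\ the eigenphases of $S$ within distance $\ell$ of $\theta$ are, in order, the numbers
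\begin{equation}\label{eq.local}
\theta+2s(1+o(1))\bigl(x_j+o(M^{-1/2})\bigr)
\end{equation}
that fall in this range.

As a first application, take $M=N$, $\ell=\vartheta n^{-5}$ and $\sigma=\ell M^{-1/2}n^{-\delta}$. By \eqref{eq.count}, all points of $\cJ$ are regular. We obtain that w.o.p.
\begin{equation}\label{eq.cluster}
\mu(\theta,\vartheta n^{-7})\le n^{1/50}\qquad\text{for all }\theta\in\cJ .
\end{equation}
Indeed, it suffices to prove this with twice the radius on a polynomially fine net. There it is trivial if $\rank P\le n^{1/50}$, and otherwise it follows from \eqref{eq.local} and Lemma~\ref{lem.rmt}(i).

\subsection{Gap statistics in regular cells}
Fix $F$ and $\eta>0$. Since $\Sine_\beta$ is ergodic, there is $p_1$ with the following property: with Palm probability at least $1-\eta$, the average of $F$ over $p_1$ consecutive positions differs from $\jap F_\beta$ by less than $\eta$.
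Call a point of a configuration \emph{bad} if the corresponding average, starting at this point, is undefined or differs from $\jap F_\beta$ by more than $2\eta$. If $n_{\mathrm{bad}}$ of the eigenphases $\theta_1,\dots,\theta_n$ are bad, then
\begin{equation}\label{eq.bad}
\cD_n(F)\le2\eta+C(n_{\mathrm{bad}}+p+p_1)/n .
\end{equation}

From now on $M=\lceil n^{1/10}\rceil$. We use the finitely many scales
$$
\ell_j=\vartheta Mn^{-1-(3+j)\delta},\qquad0\le j\le j_0=10/\delta .
$$
Fix one of them, $\ell=\ell_j$, and split the potential with $\sigma=\ell M^{-1/2}n^{-\delta}$. Cover $\cJ$ by consecutive \emph{cells} $I=[\theta_I,\theta_I+\ell)$ with $\theta_I\in\cJ$. Call $I$ regular if $\theta_I$ is $(\ell,M)$-regular. Put
$$
m_I=\mu'(\theta_I,8\ell),\qquad b_I=\bigl(\#\{\text{bad eigenphases of $S$ in }I\}-M^{0.99}n^{3\delta}\bigr)_+ .
$$

\begin{lemma}\label{lem.cells}
W.o.p.\ the sum of $b_I$ over the regular cells that meet $[\theta_1,\theta_n]$ is at most $C\eta n+o(n)$, where $C$ is an absolute constant.
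\end{lemma}

\begin{proof}
1) By Lemma~\ref{lem.schur}, w.o.p.\ $b_I=0$ for the regular cells with $m_I\le M^{0.99}$. Call the other regular cells \emph{heavy}. Take a group of heavy cells whose left ends satisfy the hypotheses of Lemma~\ref{lem.gauss}, and condition on $\gamma^\flat$.

Cover each cell of the group by consecutive tiles, from left to right, as follows. At the left end $\theta$ of a tile, compute the number $\varrho=\varrho(Y_I^\flat(\theta)/s)$ of Lemma~\ref{lem.rmt}. If $\varrho<m_I^{0.49}$, the tile has length $sm_I^{-0.48}/2$ and is called \emph{sparse}. Otherwise it has length $2s/\varrho$ and is called \emph{dense}.

By \eqref{eq.local} and Lemma~\ref{lem.rmt}(i), w.o.p.\ a sparse tile contains at most $4m_I^{0.01}$ eigenphases. Since $\ell/s=2M^{1/2}n^{2\delta}$, the sparse tiles of one cell contain at most $CM^{0.99}n^{2\delta}$ eigenphases in total.

Now consider a dense tile, rescaled to $[0,1)$. By \eqref{eq.local}, the eigenphases become the points $(1+o(1))\varrho x_j+o(1)$. Consider the largest number of bad points in $[0,1]$ over all perturbations of $\{\varrho x_j\}$ of this size. It is a function of $G_I$ alone. By Lemma~\ref{lem.rmt}(ii), the continuity of $F$ and the simplicity of $\Sine_\beta$, its expectation is at most $\eta+o(1)$.

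The same lemma shows that a dense tile contains on average at least $1-o(1)$ eigenphases, on the event where \eqref{eq.local} holds. On that event all tiles of $I$ together contain at most $m_I$ eigenphases. So, apart from a set of $\gamma^\flat$ of negligible probability, $I$ has at most $2m_I$ dense tiles.

Thus w.o.p.\ $b_I\le X_I$, where the variables $X_I\in[0,8M]$ are conditionally independent and have means at most $3\eta m_I$. By Hoeffding's inequality, w.o.p.
\begin{equation}\label{eq.group}
\sum_{I\in\text{group}}b_I\le3\eta\sum_{I\in\text{group}}m_I+M^{3/2}n^\delta .
\end{equation}

2) There are at most $CNM^{-0.99}$ heavy cells. List them in their order on the circle. Cut the list into runs, each having at most $M^3$ cells and lying in an arc of length $d/4$. This can be done with at most $CNM^{-3.99}+Cn^{2\delta}$ runs. Split each run into at most $M^2$ groups, according to the position in the list modulo $M^2$. All these groups are determined by $H'$, so w.o.p.\ \eqref{eq.group} holds for each of them. The last terms in \eqref{eq.group} add up to at most
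$$
C(NM^{-3.99}+n^{2\delta})M^{7/2}n^\delta=o(n).
$$

It remains to sum $m_I$ over the runs that meet $[\theta_1,\theta_n]$. Lemma~\ref{lem.schur} with the parameters $(8\ell,8M)$ gives $m_I\le\mu(\theta_I,16\ell)$ w.o.p. So the cells with $[\theta_I-16\ell,\theta_I+16\ell]\subset(\theta_1,\theta_n)$ contribute at most $Cn$. These runs contain only $O(M^3)$ other cells, which contribute $O(M^4)=o(n)$.
\end{proof}

\subsection{The choice of the scale and the end of the proof}
Say that $\theta\in\cJ$ \emph{admits} the scale $\ell$ if
$$
\mu(\theta,t)\le Mt/(4\ell)\qquad\text{for all}\quad\ell\le t\le2d .
$$
This property refers to $S$ only. By \eqref{eq.cluster} and \eqref{eq.count}, w.o.p.\ all points of $\cJ$ admit the scale $\ell_{j_0}\le\vartheta n^{-10}$. The \emph{type} of an eigenphase in $\cJ$ is the least $j$ such that it admits $\ell_j$. Fix $j$ and put $\ell=\ell_j$.

First we show that w.o.p.\ every cell that contains an eigenphase of type $j$ is regular. Let $I$ be a cell which is not regular. Let $t_*\ge\ell$ be the supremum of those $t\le2d$ for which $\mu'(\theta_I,t)>Mt/\ell$, and put $M_*=Mt_*/\ell$. Then $M_*\le\mu'(\theta_I,t_*)\le N$. The pair $(t_*,M_*)$ satisfies \eqref{eq.par}, and $\theta_I$ is $(t_*,M_*)$-regular. By Lemma~\ref{lem.schur}, w.o.p.\ for all $\theta\in I$,
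$$
\mu(\theta,3t_*)\ge\mu(\theta_I,2t_*)\ge Mt_*/\ell .
$$
So no point of $I$ admits the scale $\ell$.

Next we show that at most $Cn^{1+4\delta}/M$ cells contain eigenphases of type $j$. For $j=0$ this is a bound on the total number of cells. For $j\ge1$, each such eigenphase is the centre of an arc of radius $t\ge\ell_{j-1}$ which contains more than $Mt/(4\ell_{j-1})$ eigenphases. By the Vitali covering lemma and \eqref{eq.count}, the union of these arcs has length at most $CN\ell_{j-1}/M$. It contains all the cells in question, and $\ell_{j-1}=n^\delta\ell$.

By these two facts and Lemma~\ref{lem.cells}, w.o.p.\ the number of bad eigenphases of type $j$ among $\theta_1,\dots,\theta_n$ is at most
$$
C\eta n+o(n)+Cn^{1+7\delta}M^{-0.01}=C\eta n+o(n),
$$
because $7\delta<10^{-3}$. Sum over $j\le j_0$ and recall from \eqref{eq.count} that only $o(n)$ of these eigenphases lie outside $\cJ$. We obtain $n_{\mathrm{bad}}\le C\eta n$ w.o.p., with $C$ independent of $\eta$. Since $\eta>0$ was arbitrary, \eqref{eq.bad} completes the proof of Theorem~\ref{thm.gen}, and hence of Theorems~\ref{thm.high} and~\ref{thm.fixed}. \qed

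\end{document}
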